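\documentclass[12pt]{amsart}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\C}{\mathbb C}
\newcommand{\KE}{\mathrm{KE}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Non-canonical limits of the Chern-Ricci flow]{Diameter bounds and non-canonical Gromov-Hausdorff limits for the Chern-Ricci flow on minimal models of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

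\begin{abstract}
We settle a conjecture of Tosatti and Weinkove on the Chern-Ricci flow on compact complex manifolds with nef and big canonical bundle. The conjectured diameter bound holds in every dimension and for every initial Hermitian metric, as do volume non-collapsing and subsequential Gromov-Hausdorff convergence. The conjectured limit is correct when the canonical model has isolated singularities, but it is wrong in general, in every dimension $n\ge3$. On an explicit projective threefold, and for an open dense set of initial metrics, the flow contracts a curve of singular points of the canonical model to a point. The limit is then not even homeomorphic to the canonical model.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In the analytic Minimal Model Program of Song and Tian \cite{ST17}, the K\"ahler-Ricci flow deforms a minimal model of general type to its canonical model, as a metric space. The Chern-Ricci flow of Tosatti and Weinkove \cite{TW15} can be started from any Hermitian metric, and one may ask whether it does the same.

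Let $X$ be a compact connected complex manifold of dimension $n\ge2$ with $K_X$ nef and big, and let $\omega_0$ be a Hermitian metric. The normalized Chern-Ricci flow
\begin{equation}\label{flow}
\frac{\partial}{\partial t}\omega(t)=-\mathrm{Ric}^C(\omega(t))-\omega(t),\qquad \omega(0)=\omega_0,
\end{equation}
exists for all $t\ge0$. Gill \cite{Gil13} proved that $\omega(t)$ converges in $C^\infty_{loc}(X\setminus E)$ to a K\"ahler-Einstein metric $\omega_{\KE}$, where $E=\operatorname{Null}(K_X)$. We write $d_t$ for the distance function of $\omega(t)$. In this normalization, the conjecture of Tosatti and Weinkove reads as follows.

\begin{conjecture}[{\cite[Conjecture 4.1]{TW22}}]\label{conj}
For every $\omega_0$, the diameter of $(X,d_t)$ is bounded, and $(X,d_t)$ converges in the Gromov-Hausdorff topology to the metric completion of $(X\setminus E,\omega_{\KE})$.
\end{conjecture}

For K\"ahler $\omega_0$ this is a theorem of Wang \cite{Wan18}, which followed work of Guo-Song-Weinkove \cite{GSW16}, Tian-Zhang \cite{TZ16} and Guo \cite{Guo17}; see Lee-Tosatti-Zhang \cite{LTZ26} for another proof. The work closest to ours is due to Sun. Assuming that $\omega_0$ is K\"ahler near $E$, he proved in \cite{Sun26a} the diameter bound, volume non-collapsing and subsequential convergence, and he proved the whole conjecture if in addition $X$ is K\"ahler. In \cite{Sun26b} he removed the assumption for $n=2$, and indicated that for $n\ge3$ it can be weakened to high order vanishing of $d\omega_0$ along $E$.

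Our first result needs no assumption on $\omega_0$ or on $n$.

\begin{theorem}\label{thmA}
There are constants $C,c,\gamma>0$, depending only on $(X,\omega_0)$, such that:
\begin{enumerate}
\item $d_t\le C\,d_0^{\,\gamma}$ for all $t\ge0$. In particular $\operatorname{diam}(X,d_t)\le C$.
\item $\operatorname{Vol}_{\omega(t)}B_{\omega(t)}(x,r)\ge c\,r^{2n/\gamma}$ for all $t\ge0$, $x\in X$ and $0<r\le1$.
\item Every sequence $t_j\to\infty$ has a subsequence along which $d_t$ converges uniformly to a continuous pseudo-distance $d_\infty$. Along it, $(X,d_t)$ converges in the Gromov-Hausdorff topology to the compact metric space $X/\{d_\infty=0\}$.
\end{enumerate}
\end{theorem}

Let $f:X\to Y$ be the map to the canonical model, and let $D$ be the singular set of $Y$. The completion in Conjecture \ref{conj} is $Y$ with a distance $d_{\KE}$ (see Theorem \ref{GSS}). Let $d_D$ be the largest pseudo-distance on $Y$ which is at most $d_{\KE}$ and vanishes on each connected component of $D$. The associated metric space $Y_D$ is obtained from $Y$ by contracting each component of $D$ to a point.

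\begin{theorem}\label{thmB}
Every limit $d_\infty$ descends to $Y$ and satisfies
\[
d_D\le d_\infty\le d_{\KE}.
\]
In particular, Conjecture \ref{conj} holds if $Y$ has isolated singularities.
\end{theorem}

This contains the result of \cite{Sun26b}. It also proves the conjecture, for all initial metrics, on the non-K\"ahler small resolution constructed in \cite{Sun26a}.

K\"ahler initial metrics attain the upper bound in Theorem \ref{thmB}. Our main result is that the lower bound is attained too. Let $M$ be the minimal resolution of a quintic surface in $\mathbb P^3$ whose only singularity is an $A_3$ point $p_0$. Let $\Gamma\cong\mathbb P^1$ be one of the two end curves of the exceptional chain, and let $\Sigma$ be a compact Riemann surface of genus at least two. On $X=M\times\Sigma$ we have $D=\{p_0\}\times\Sigma$. Given $\omega_0$ and $z\in\Sigma$, put
\[
\mathcal T_z=\operatorname{span}_{\mathbb R}\big\{\,d\omega_0(e,Je,\cdot)|_{T_z\Sigma}\ :\ e\text{ tangent to }\Gamma\times\{z\}\,\big\}\subset T_z^*\Sigma .
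\]

\begin{theorem}\label{thmC}
Let $X=M\times\Sigma$.
\begin{enumerate}
\item If $\mathcal T_z\ne0$ for some $z$, then no subsequential Gromov-Hausdorff limit of the flow is isometric to $(Y,d_{\KE})$.
\item If $\mathcal T_z=T^*_z\Sigma$ for almost every $z$, then $(X,d_t)$ converges to $Y_D$ as $t\to\infty$. This space is not homeomorphic to $Y$.
\item The hypothesis of \textup{(2)} holds on an open dense set of Hermitian metrics in the $C^\infty$ topology. It also holds for some pluriclosed metrics arbitrarily $C^\infty$-close to any given K\"ahler metric.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
In every dimension $n\ge3$ there is a projective minimal model of general type on which the flow, for a suitable $\omega_0$, converges to a space not homeomorphic to the canonical model. Thus Conjecture \ref{conj} is false for all $n\ge3$.
\end{corollary}

So the local K\"ahler hypothesis of \cite{Sun26a} can be dropped from the diameter and non-collapsing estimates, but not from the identification of the limit.

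\begin{remark}
We do not decide whether the subsequential limits coincide for every $(X,\omega_0)$. The proofs of Theorems \ref{thmA} and \ref{thmB} use Theorem \ref{GSS}, which for non-K\"ahler $X$ comes from a recent preprint of Guo-Song-Sturm \cite{GSS26}. The counterexample does not depend on it.
\end{remark}

We now describe the proofs. The papers \cite{Sun26a,Sun26b} adapt the Green's function method of Guo-Phong-Song-Sturm \cite{GPSS24}, which requires bounds on the torsion of $\omega(t)$. We work with potentials instead. We show that the potential of the flow is within $O(te^{-t})$ of the K\"ahler-Einstein potential, which is H\"older continuous, and that $\omega(t)\le Ce^{Ct}\omega_0$. The first estimate controls large scales and the second controls small scales. Together they allow us to apply Y.~Li's argument \cite{Li21}, which deduces H\"older bounds for distances from Morrey's lemma; see \cite{Vu23} for a Hermitian version of that argument.

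For the counterexample, let $(x,y)$ be orbifold coordinates at $p_0$, let $z$ be a coordinate on $\Sigma$, and put $\ve=e^{-t}$. The coordinate on $\Gamma$ is $\zeta=y/x^3$. Where $|x|^3\approx\lambda$, the form $\ve\omega_0$ therefore concentrates in the thin tube $|y|\lesssim\lambda$. We prove that for $\lambda=\ve/N$ the flow in this tube is weakly close to a metric of the form
\[
|dx|^2+|dy|^2+|dz+\ve A(\zeta)\,d\zeta|^2,
\]
where $\partial A/\partial\bar\zeta$ is a component of $d\omega_0$. A path which winds once around a loop in the $\zeta$-plane, keeping $dz+\ve A\,d\zeta=0$, has length of order $\lambda$. It advances in $z$ by $\ve\oint A\,d\zeta$. Hence one can travel along $D$ at a cost of order $1/N$, and $N$ is arbitrary.

Section \ref{s2} contains the estimates for the potential. Theorems \ref{thmA} and \ref{thmB} are proved in Sections \ref{s3} and \ref{s4}. Section \ref{s5} gives an improvement of flatness lemma, which Section \ref{s6} uses to justify the model above. Theorem \ref{thmC} and Corollary \ref{cor} are proved in Section \ref{s7}.

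\section{Preliminary estimates for the Chern-Ricci flow}\label{s2}

We write $dd^c=i\partial\bar\partial$, $\Delta_\omega=\tr_\omega dd^c$ and $\ve=e^{-t}$. Constants $C,c>0$ are independent of $t$.

\subsection{The canonical model}
Since $K_X$ is big, $X$ has a projective modification. The pullback of $K_X$ to it is nef and big, and its section ring is finitely generated by \cite{BCHM10}. Hence $K_X$ is semiample \cite[Theorem 2.3.15]{Laz04}. We obtain a bimeromorphic morphism $f:X\to Y$ onto a projective variety with canonical singularities, with $K_Y$ ample and $K_X=f^*K_Y$. Being crepant, $f$ is an isomorphism exactly over $Y\setminus D$, and $E=f^{-1}(D)$.

Sections generating a multiple of $K_X$ give a smooth volume form $\Omega$ with $\chi:=dd^c\log\Omega\ge0$. By \cite{EGZ09} there is a unique bounded $\chi$-plurisubharmonic function $\vp_\infty$, smooth on $X\setminus E$, with
\[
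\omega_{\KE}=\chi+dd^c\vp_\infty,\qquad \omega_{\KE}^n=e^{\vp_\infty}\Omega .
\]
By \cite[Theorem 1.1]{CT15} and \cite[Theorem 3.17]{Bou04} there is a quasi-plurisubharmonic function $\psi\le0$, smooth on $X\setminus E$ and tending to $-\infty$ along $E$, such that
\[
\chi+dd^c\psi\ge c_0\,\omega_0\qquad\text{for some }c_0>0 .
\]

For $s\in H^0(X,kK_X)$ let $|s|^2=|s|^2_\Omega e^{-k\vp_\infty}$ be the pointwise norm induced by $\omega_{\KE}^n$, and let $\|s\|^2=\int_X|s|^2\omega_{\KE}^n$.

\begin{theorem}[{\cite[Corollary 1.1 and Theorem 1.4]{GSS26}}]\label{GSS}
\
\begin{enumerate}
\item The identity of $Y\setminus D$ extends to a homeomorphism from $Y$ to the metric completion of $(Y\setminus D,\omega_{\KE})$.
\item There are $m\in\mathbb N$ and $C>0$ such that, for every positive multiple $k$ of $m$, an orthonormal basis $\{s_j\}$ of $H^0(X,kK_X)$ satisfies
\[
C^{-1}k^n\le\sum_j|s_j|^2\le Ck^n .
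\]
\end{enumerate}
\end{theorem}

For K\"ahler $X$, these statements are in \cite{Son14} and \cite[Theorem 3.2]{LTZ26}. In that case the next lemma is contained in \cite[Theorem 3.1]{LTZ26}. Its proof is the argument of Guo-Ko\l odziej-Song-Sturm \cite{GKSS25}, which we include to cover non-K\"ahler $X$.

\begin{lemma}\label{holder}
The function $\vp_\infty$ is H\"older continuous on $(X,\omega_0)$, with some exponent $\alpha\in(0,1]$.
\end{lemma}

\begin{proof}
All degrees below are multiples of $m$. Let $\nabla$ be the Chern connection of the smooth metric $|\cdot|_\Omega$. Let $G_k<\infty$ be the best constant such that $|\nabla s|\le G_kk^{n/2}\|s\|$ for all $s\in H^0(X,kK_X)$. Here we measure with $\omega_0$ on forms and with $|\cdot|$ on the line bundle.

For large $k$, choose $\ell$ with $k/(2n+6)\le\ell\le k/(n+3)$. Let $g=(g_j)$ be an orthonormal basis of $H^0(X,\ell K_X)$. We apply Skoda's division theorem \cite{Sko72,Var08} on an affine open subset of $Y\setminus D$. Since the Einstein metric on $K_X$ is positively curved and $k\ge(n+2)\ell+1$, it writes any $s\in H^0(X,kK_X)$ as $s=\sum g_ju_j$, with
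\[
\int\frac{\sum|u_j|^2}{|g|^{2(n+1)}}\,\omega_{\KE}^n\le(n+1)\int\frac{|s|^2}{|g|^{2(n+2)}}\,\omega_{\KE}^n .
\]
By Theorem \ref{GSS}(2), $\sum\|u_j\|^2\le C\ell^{-n}\|s\|^2$. In particular the $u_j$ extend to sections of $(k-\ell)K_X$ on $X$. Pointwise we have
\begin{align*}
\textstyle\sum|g_j|^2&\le C\ell^n, &\textstyle\sum|u_j|^2&\le Ck^n\ell^{-n}\|s\|^2,\\
\textstyle\sum|\nabla g_j|^2&\le CG_\ell^2\ell^n, &\textstyle\sum|\nabla u_j|^2&\le CG_{k-\ell}^2k^n\ell^{-n}\|s\|^2 .
\end{align*}
The Leibniz rule gives $G_k\le C(G_\ell+G_{k-\ell})$. Both indices on the right are at most $(1-c)k$, so by induction $G_k\le Ck^p$ for some $p$.

Now put $\vp_k=\frac1k\log\big(k^{-n}\sum|s_j|_\Omega^2\big)$. Then $|\vp_k-\vp_\infty|\le C/k$ and $|d\vp_k|_{\omega_0}\le Ck^p$. Thus $|\vp_\infty(x)-\vp_\infty(x')|\le C/k+Ck^pd_0(x,x')$, and we optimize in $k$.
\end{proof}

\subsection{The rate of convergence}
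Put $\hat\omega_t=(1-\ve)\chi+\ve\omega_0$. The flow \eqref{flow} is equivalent to
\begin{equation}\label{MA}
\omega(t)=\hat\omega_t+dd^c\vp,\qquad \dot\vp+\vp=\log\frac{\omega(t)^n}{\Omega},\qquad\vp(0)=0 .
\end{equation}
Since $\hat\omega_t^n\le C\Omega$, the maximum principle gives $\vp\le C$.

\begin{proposition}\label{rate}
On $X\times[0,\infty)$ we have $|\vp-\vp_\infty|+|\dot\vp|\le C(1+t)e^{-t}$.
\end{proposition}

\begin{proof}
\textbf{Step 1: the lower bound for $\vp$.} For $\delta\in(0,1)$ put
\[
\underline\vp=(1-\ve)\big((1-\delta)\vp_\infty+\delta\psi\big)-A(t\ve+\delta).
\]
On $X\setminus E$ we have $\partial_t\underline\vp+\underline\vp\le(1-\delta)\vp_\infty-A(\ve+\delta)$, and
\[
\hat\omega_t+dd^c\underline\vp\ge(1-\ve)(1-\delta)\,\omega_{\KE}+(1-\ve)\delta\,c_0\omega_0+\ve\,\omega_0 .
\]
By concavity of $\log\det$,
\[
\log\frac{(\hat\omega_t+dd^c\underline\vp)^n}{\Omega}\ge(1-\delta)\vp_\infty-C(\ve+\delta).
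\]
So $\underline\vp$ is a strict subsolution of \eqref{MA} for a large $A$ independent of $\delta$. The difference $\vp-\underline\vp$ is positive for small $t$, and for $t>0$ it tends to $+\infty$ along $E$. By the maximum principle it stays positive. Letting $\delta\to0$ gives $\vp\ge\vp_\infty-C(1+t)\ve$.

\textbf{Step 2: the upper bound for $\vp$.} Now let $A=1/c_0$, and take $t$ so large that $A\ve\le1/2$. The function
\[
w=(1-A\ve)\vp+A\ve\psi-\vp_\infty
\]
tends to $-\infty$ along $E$. At a spatial maximum of $w$,
\[
(1-A\ve)\,\omega(t)\le\omega_{\KE}+\ve\omega_0-A\ve(\chi+dd^c\psi)\le\omega_{\KE}.
\]
There $\dot\vp+\vp\le\vp_\infty+C\ve$, and hence
\[
\dot w+w=(1-A\ve)(\dot\vp+\vp)+A\ve\vp-\vp_\infty\le C\ve .
\]
It follows that $w\le C(1+t)\ve$, so
\begin{equation}\label{upper}
\vp\le\vp_\infty+C\ve(1+t-\psi).
\end{equation}
Since $e^{-c\psi}$ is integrable for small $c>0$, Jensen's inequality bounds the mean of $-\psi$ over a small coordinate ball $B(x,\rho)$ by $C(1+|\log\rho|)$. Also $dd^c\vp\ge-C\omega_0$. The submean inequality, \eqref{upper} and Lemma \ref{holder} now give
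\[
\vp(x)\le\vp_\infty(x)+C\rho^\alpha+C\ve(1+t+|\log\rho|).
\]
We take $\rho=\ve^{1/\alpha}$.

\textbf{Step 3: the time derivative.} The Chern scalar curvature $S_C$ satisfies
\[
(\partial_t-\Delta_\omega)(S_C+n)=|\mathrm{Ric}^C+\omega|^2-(S_C+n),
\]
so $S_C+n\ge-Ce^{-t}$. Since $\ddot\vp+\dot\vp=-(S_C+n)$, we get $\partial_t(e^t\dot\vp)\le C$. Thus $e^s\dot\vp(s)\le e^t\dot\vp(t)+C$ for $s\in[t,t+1]$, and $e^s\dot\vp(s)\ge e^t\dot\vp(t)-C$ for $s\in[t-1,t]$. Multiplying by $e^{-s}$, integrating, and using Steps 1 and 2, we obtain $|e^t\dot\vp|\le C(1+t)$.
\end{proof}

In particular,
\begin{equation}\label{vol}
\Big|\log\frac{\omega(t)^n}{\omega_{\KE}^n}\Big|\le C(1+t)e^{-t}.
\end{equation}

\begin{proposition}\label{C2}
There is $b\ge1$ such that $\omega(t)\le Ce^{bt}\omega_0$ on $X\times[0,\infty)$.
\end{proposition}

\begin{proof}
The metrics $\tilde\omega=e^t\omega(t)$ solve the unnormalized flow in the time $s=e^t-1$. Put $\Box=\partial_s-\Delta_{\tilde\omega}=e^{-t}(\partial_t-\Delta_\omega)$. From \eqref{MA},
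\begin{align*}
(\partial_t-\Delta_\omega)\vp&=\dot\vp-n+\tr_\omega\hat\omega_t,\\
(\partial_t-\Delta_\omega)\dot\vp&=\ve\tr_\omega(\chi-\omega_0)-\dot\vp .
\end{align*}
So $v=nt+\vp-(e^t-1)\dot\vp$ satisfies $\Box v=\tr_{\tilde\omega}\omega_0$ and $v(0)=0$. The maximum principle and Proposition \ref{rate} give
\[
0\le v\le C(1+t).
\]

Let $H=\tr_{\omega_0}\tilde\omega$. By \cite[Proposition 3.1]{TW15} with reference metric $\omega_0$, and the Cauchy-Schwarz inequality, there is $C_1=C_1(\omega_0)$ such that, wherever $H\ge1$,
\[
\Box\log H\le C_1\tr_{\tilde\omega}\omega_0+\frac{C_1}{H}(\tr_{\tilde\omega}\omega_0)^{1/2}\,|\partial\log H|_{\tilde\omega}.
\]
Following a device of Phong-Sturm \cite{PS10}, consider
\[
Q=\log H-Av+\frac1{1+v},\qquad A=C_1+1,
\]
on a compact time interval. Suppose that $Q$ attains its maximum at a positive time and at a point where $H\ge1$. There $|\partial\log H|_{\tilde\omega}\le(A+1)|\partial v|_{\tilde\omega}$, so
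\begin{align*}
0\le\Box Q&\le-\tr_{\tilde\omega}\omega_0+\frac CH(\tr_{\tilde\omega}\omega_0)^{1/2}|\partial v|_{\tilde\omega}-\frac{2|\partial v|^2_{\tilde\omega}}{(1+v)^3}\\
&\le\Big(\frac{C(1+v)^3}{H^2}-1\Big)\tr_{\tilde\omega}\omega_0 .
\end{align*}
Thus $H\le C(1+v)^{3/2}$ at that point, and $Q\le C$. In the remaining cases $Q\le C$ is clear. Therefore $H\le Ce^{Av}\le Ce^{Ct}$.
\end{proof}

\section{Diameter and volume non-collapsing estimates}\label{s3}

\begin{proof}[Proof of Theorem \ref{thmA}]
We work in a fixed finite atlas, with Euclidean balls $B_\rho$ of small radius $\rho\le1$. Put $2\gamma=\min\{\alpha,1/(2b)\}$. We claim that
\begin{equation}\label{morrey}
\int_{B_\rho}\tr_{\omega_0}\omega(t)\le C\rho^{2n-2+2\gamma}\qquad\text{for all }t\ge0 .
\end{equation}

If $\rho\le e^{-bt}$, then $\tr_{\omega_0}\omega(t)\le C/\rho$ by Proposition \ref{C2}, which gives \eqref{morrey}.

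If $\rho\ge e^{-bt}$, then Lemma \ref{holder} and Proposition \ref{rate} give
\[
\osc_{B_{2\rho}}\vp\le C\rho^\alpha+Ce^{-t/2}\le C\rho^{2\gamma}.
\]
Multiply the Euclidean trace of $\omega(t)=\hat\omega_t+dd^c\vp$, which is positive, by a cutoff function on $B_{2\rho}$, and integrate by parts twice. This bounds the left side of \eqref{morrey} by $C\rho^{2n}+C\rho^{2n-2}\osc_{B_{2\rho}}\vp$, and the claim follows.

As in \cite{Li21}, the Lipschitz function $F=d_t(x,\cdot)$ satisfies $|dF|^2_{\omega_0}\le C\tr_{\omega_0}\omega(t)$ almost everywhere. Hence $\int_{B_\rho}|dF|_{\omega_0}\le C\rho^{2n-1+\gamma}$. Morrey's lemma \cite[Theorem 7.19]{GT01} gives (1).

By (1), $B_{\omega(t)}(x,r)$ contains $B_{\omega_0}(x,(r/C)^{1/\gamma})$. By \eqref{vol}, $\omega(t)^n\ge c\,\omega_0^n$. This gives (2).

Finally, (1) makes the functions $d_t$ equicontinuous on $X\times X$, so (3) follows from the Arzel\`a-Ascoli theorem.
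\end{proof}

\section{Comparison of the limit distances}\label{s4}

\begin{proof}[Proof of Theorem \ref{thmB}]
Gill's theorem gives $d_\infty(x,x')\le d_{\KE}(f(x),f(x'))$ for $x,x'\in X\setminus E$. Both sides are continuous on $X\times X$, by Theorems \ref{thmA} and \ref{GSS}(1). So the inequality holds everywhere, and $d_\infty$ descends to $Y$.

For the lower bound, let $D_1,\dots,D_k$ be the components of $D$. Fix $x\in X$ and put $F=d_D(f(x),\cdot)$. This function is $1$-Lipschitz for $d_{\KE}$ and has a constant value $a_j$ on $D_j$. For $\eta\in(0,1)$, let $\Theta(s)$ be the measure of
\[
[0,s]\setminus\bigcup_j(a_j-\eta,a_j+\eta).
\]
Then $\Theta\circ F\circ f$ is locally constant in a neighborhood of $E$. Outside that neighborhood, $\omega(t)\ge(1-\eta)^2\omega_{\KE}$ for large $t$. Hence $(1-\eta)\,\Theta\circ F\circ f$ is $1$-Lipschitz for $d_t$, and
\[
d_t(x,x')\ge(1-\eta)\big(d_D(f(x),f(x'))-2k\eta\big).
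\]
Let $t\to\infty$ and then $\eta\to0$.

If $D$ is finite then $d_D=d_{\KE}$. All subsequential limits then agree, so the whole flow converges.
\end{proof}

\section{Elliptic tools}\label{s5}

We need an improvement of flatness for the Monge-Amp\`ere equation with a background metric that is uncontrolled, apart from ellipticity, near a complex hyperplane. The proof follows Savin's method for small perturbation solutions \cite{Sav07}. The coordinates on $\C^3$ are $w=(x,y,z)$.

\begin{lemma}\label{flat}
For every $\Lambda\ge1$ there are $\theta,\delta\in(0,1/2)$ with the following property. Let $\beta,\beta_0$ be Hermitian metrics on $B_1\subset\C^3$ with eigenvalues in $[\Lambda^{-1},\Lambda]$. Assume that $\beta_0$ is constant and that $|\beta-\beta_0|\le\delta$ on $\{|y|\ge\delta\}$. Let $0<\kappa\le\delta$, and let $U$ be a smooth function with
\[
|U|\le1,\qquad\beta+\kappa\,dd^cU>0,\qquad\Big|\log\frac{(\beta+\kappa\,dd^cU)^3}{\beta^3}\Big|\le\delta\kappa .
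\]
Then there is a real affine function $L$ with $|U-L|\le\theta^{13/7}$ on $B_\theta$.
\end{lemma}

\begin{proof}
In this proof $c$ and $C$ depend only on $\Lambda$. Let $\nu_j$ be the eigenvalues of $dd^cU$ with respect to $\beta$, so that $|\sum\log(1+\kappa\nu_j)|\le\delta\kappa$. Since $\log(1+s)\le s$,
\begin{equation}\label{sub}
\Delta_\beta U\ge-\delta .
\end{equation}
Suppose that at some point all $\nu_j\ge-m$, where $0\le m\kappa\le1/2$. Then $\log(1+\kappa\nu_j)\le(\delta+4m)\kappa$ for each $j$, so $|\nu_j|\le C(m+\delta)$. Using $\log(1+s)\ge s-2s^2$ for $s\ge-1/2$, we obtain at that point
\begin{equation}\label{super}
\Delta_\beta U\le\delta+C\kappa(m+\delta)^2\le C(m+\delta).
\end{equation}

\textbf{Step 1.} We claim that for concentric balls $B_s\subset B_{8s}\subset B_1$ with $\kappa\le cs^2$,
\begin{equation}\label{osc}
\osc_{B_s}U\le(1-c)\osc_{B_{8s}}U+C\delta .
\end{equation}
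Subtracting a constant, assume $\inf_{B_{8s}}U=0$, and put $a=\sup_{B_{8s}}U\le2$. The claim is clear if $a<\delta$ or if $\inf_{B_s}U\ge a/10$, so assume neither.

For $p\in B_s$, minimize $U+\frac a{10s^2}|w-p|^2$ over $\overline B_{4s}$. The minimum is at most $a/2$, while the boundary values are at least $9a/10$. So it is attained at an interior point $w$, where $U(w)\le a/2$ and $D^2U(w)\ge-\frac a{5s^2}I$. By \eqref{super} and the ellipticity of $\Delta_\beta$, we have $|D^2U(w)|\le Ca/s^2$. The map $w\mapsto p=w+5s^2a^{-1}\nabla U(w)$ thus has bounded Jacobian on the set of these points, and it maps that set onto $B_s$. By the area formula,
\[
|\{U\le a/2\}\cap B_{4s}|\ge cs^6 .
\]
By \eqref{sub}, the weak Harnack inequality \cite[Theorem 9.22]{GT01} applies to $a-U\ge0$ on $B_{8s}$. It gives $\inf_{B_{4s}}(a-U)\ge ca-C\delta$, which proves \eqref{osc}.

\textbf{Step 2.} Fix $\theta$ so small that, for every admissible $\beta_0$, each $\beta_0$-harmonic function bounded by $1$ on $B_1$ is within $\frac12\theta^{13/7}$ of its first order Taylor polynomial on $B_\theta$.

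Suppose that the lemma fails for a sequence with $\delta_k\to0$. We may assume that the constant metrics converge to some $\beta_0$. Then $\beta_k\to\beta_0$ locally uniformly on $\{y\ne0\}$. Iterating \eqref{osc} shows that a subsequence of $U_k$ converges locally uniformly in $B_1$ to a continuous function $U_\infty$.

On $\{y\ne0\}$, the function $U_\infty$ is a viscosity subsolution of $\Delta_{\beta_0}U=0$ by \eqref{sub}. It is also a supersolution. Indeed, let a smooth function $\phi$ touch it strictly from below. At nearby local minima of $U_k-\phi$, the first inequality in \eqref{super} applies with a fixed $m$, and gives $\Delta_{\beta_k}\phi\le\Delta_{\beta_k}U_k\le o(1)$.

So $U_\infty$ is bounded and harmonic outside $\{y=0\}$. This set has real codimension two and is therefore removable. The Taylor polynomial of $U_\infty$ then satisfies the conclusion for large $k$, a contradiction.
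\end{proof}

\section{The flow near a curve of $A_3$ singularities}\label{s6}

\subsection{The threefold}
Consider the quintic
\[
X_0^3X_1X_2-X_0X_3^4+G(X_1,X_2,X_3)=0,
\]
where $G$ is a general form of degree five. By Bertini's theorem it is smooth away from $p_0=[1:0:0:0]$. At $p_0$ it has an $A_3$ singularity, since $G$ has weight greater than one for the weights $(\frac12,\frac12,\frac14)$. Its canonical bundle $\mathcal O(1)$ is ample, and its minimal resolution $M$ is crepant. From now on $X=M\times\Sigma$, so $Y$ is the product of this quintic with $\Sigma$.

The singularity is the quotient of $\C^2$ by $(x,y)\mapsto(ix,-iy)$. A neighborhood of $\Gamma$ in $M$ is covered by two charts, with coordinates
\[
(\zeta,\sigma)=\Big(\frac y{x^3},\,x^4\Big),\qquad(\zeta',\sigma')=\Big(\frac{x^3}y,\,\frac{y^2}{x^2}\Big).
\]
In them $\Gamma$ is given by $\sigma=0$ and by $\sigma'=0$.

We have $\omega_{\KE}=\omega_M+\omega_\Sigma$. Here $\omega_\Sigma$ is hyperbolic, and $\omega_M$ is the orbifold K\"ahler-Einstein metric \cite{Kob85}, which is a smooth metric in the coordinates $(x,y)$. Thus Theorem \ref{GSS}(1) is immediate for this $X$. So is Lemma \ref{holder}, by the \L ojasiewicz inequality, since $\vp_\infty$ is smooth in $(x,y)$. Theorem \ref{GSS}(2) was used only to prove that lemma.

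Fix a coordinate $z$ on $\Sigma$, defined near $\{|z|\le2\}$, and write $\omega_\Sigma=g(z)\,i\,dz\wedge d\bar z$. Let $h$ be the restriction of $\omega_0$ to $\Gamma\times\Sigma$.

\begin{lemma}\label{decomp}
On $\{\zeta\in\C,\ |z|\le2\}$ there are smooth functions $\phi,A,B$ with
\[
h=dd^c\phi+iA\,d\zeta\wedge d\bar z+i\bar A\,dz\wedge d\bar\zeta+B\,i\,dz\wedge d\bar z,
\]
\[
|\phi|+|B|\le C\log(2+|\zeta|),\qquad|A|+|A_z|+|A_{\bar z}|\le\frac C{1+|\zeta|}.
\]
The space $\mathcal T_z$ is spanned by the covectors $\tau_\zeta=\re\big(A_{\bar\zeta}(\zeta,z)\,d\bar z\big)$, $\zeta\in\C$.
\end{lemma}

\begin{proof}
Put $\ell=\log(1+|\zeta|^2)$ and $a(z)=\frac1{2\pi}\int_{\Gamma\times\{z\}}h$. Solving Poisson's equation on each fibre gives $\phi_0\in C^\infty(\Gamma\times\Sigma)$ such that the smooth form $h-a\,dd^c\ell-dd^c\phi_0$ vanishes on the fibres. Let $iA_0$ be its $d\zeta\wedge d\bar z$ coefficient. Since $A_0\,d\zeta$ is smooth on $\mathbb P^1$, the function $A_0$ and its $z$-derivatives are $O((1+|\zeta|)^{-2})$. Expanding $dd^c(a\ell)$ gives the decomposition, with $\phi=\phi_0+a\ell$ and $A=A_0-a_{\bar z}\ell_\zeta$.

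The part of $dh$ containing $d\zeta\wedge d\bar\zeta$ is $-2i\,d\zeta\wedge d\bar\zeta\wedge\tau_\zeta$. This proves the last assertion.
\end{proof}

\subsection{The model metric}
Fix $N\ge1$ and put
\[
\lambda=\ve/N,\qquad r=\lambda^{1/3},\qquad\rho_0=r^{5/4}.
\]
For $|z_0|\le1$ let $w_0=(r,0,z_0)$. For large $t$, the Euclidean ball $\mathcal B=B(w_0,\rho_0)$ in the coordinates $w=(x,y,z)$ embeds in $X\setminus E$. Norms without a subscript are Euclidean in these coordinates. The constants $C_N$ may depend on $N$, but not on $t$ or $z_0$.

On $\mathcal B$ we have $x/r\to1$ and $d\zeta=x^{-3}dy-3\zeta x^{-1}dx$. Therefore
\begin{equation}\label{zeta}
|d\zeta|\le\frac C\lambda,\qquad c\Big(1+\frac{|y|}\lambda\Big)\le1+|\zeta|\le\frac1\lambda .
\end{equation}
Let $g_0=g(z_0)$, and let $\omega_M(0)$ be the constant form given by $\omega_M$ at $x=y=0$. Define
\begin{gather*}
\beta_0=\omega_M(0)+g_0\,i\,dz\wedge d\bar z,\qquad\beta_1=\omega_M(0)+g_0\,i\,\vartheta\wedge\bar\vartheta,\\
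\vartheta=dz+\ve g_0^{-1}A(\zeta,z_0)\,d\zeta .
\end{gather*}
Since $d\zeta$ involves only $dx$ and $dy$, Lemma \ref{decomp} and \eqref{zeta} give
\begin{equation}\label{model}
\beta_1^3=\beta_0^3,\qquad|\beta_1-\beta_0|\le C_N\frac\lambda{\lambda+|y|}.
\end{equation}
In particular the eigenvalues of $\beta_1$ lie in $[C_N^{-1},C_N]$.

\begin{lemma}\label{first}
For large $t$ we can write $\omega(t)=\beta+dd^cu$ on $\mathcal B$, with $u$ smooth and
\[
|\beta-\beta_1|\le C_Nr,\qquad\Big|\log\frac{\omega(t)^3}{\beta^3}\Big|\le C_Nr,\qquad|u|\le r^{1/3}\rho_0^2 .
\]
\end{lemma}

\begin{proof}
Let $\pi=(\zeta,z):\mathcal B\to\Gamma\times\Sigma$. We first show that
\begin{equation}\label{retract}
|\omega_0-\pi^*h|\le Cr^{-2}.
\end{equation}
Where $|\zeta|\le1$, the smoothness of $\omega_0$ in the first chart gives
\[
|\omega_0-\pi^*h|\le C|\sigma|(1+|d\zeta|)^2+C|d\sigma|(1+|d\zeta|+|d\sigma|).
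\]
Here $|\sigma|\le Cr^4$, $|d\sigma|\le Cr^3$ and $|d\zeta|\le Cr^{-3}$, so \eqref{retract} holds. Where $|\zeta|\ge1$, the same inequality holds in the second chart. There we use $|y|\le\min\{Cr^3|\zeta|,r^{5/4}\}$ to get
\begin{gather*}
|\sigma'|\le C\min\{r^4|\zeta|^2,r^{1/2}\},\qquad|d\sigma'|\le C\min\{r|\zeta|,r^{-3/4}\},\\
|d\zeta'|\le Cr^{-3}|\zeta|^{-2}.
\end{gather*}
Again \eqref{retract} follows.

On $\mathcal B$ we have $\omega_{\KE}=\beta_0+O(r)$ and $|\chi|\le C$. Since $\ve=Nr^3$, we obtain
\begin{align*}
\omega(t)&=\omega_{\KE}+\ve(\omega_0-\chi)+dd^c(\vp-\vp_\infty)\\
&=\beta_0+\ve\pi^*h+dd^c(\vp-\vp_\infty)+O(Nr).
\end{align*}
Insert the decomposition of Lemma \ref{decomp}. The term containing $B$ contributes $O(\ve|\log\lambda|)$. Replacing $A(\zeta,z)$ by $A(\zeta,z_0)$ costs $C\ve\rho_0|d\zeta|\le CN\rho_0$. Both errors are at most $C_Nr$.

It remains to account for the term $\ve^2g_0^{-1}|A(\zeta,z_0)|^2\,i\,d\zeta\wedge d\bar\zeta$ of $\beta_1$. On $\mathcal B$ it equals $\ve^2dd^cq$, where
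\[
q(\zeta)=\frac1{\pi g_0}\int_{|s|\le2/\lambda}\log|\zeta-s|^2\,|A(s,z_0)|^2\,d^2s,\qquad|q|\le C|\log\lambda|^2 .
\]
So $u=\vp-\vp_\infty+\ve\phi-\ve^2q$ and $\beta=\omega(t)-dd^cu$ satisfy the first estimate. The second follows from the first, together with \eqref{vol} and \eqref{model}. Finally, Proposition \ref{rate} gives $|u|\le C_Nr^3|\log r|$, while $r^{1/3}\rho_0^2=r^{17/6}$.
\end{proof}

The bound on $u$ is much larger than $\lambda^2$, so it says nothing yet at the scale $\lambda$. We reach that scale by iterating Lemma \ref{flat}, in the manner of Caffarelli \cite{Caf89}.

\begin{proposition}\label{close}
Fix $N,R\ge1$. For all large $t$ and all $|z_0|\le1$ there is a smooth function $\tilde u$ on $B(w_0,R\lambda)$ such that
\[
|\omega(t)-\beta_1-dd^c\tilde u|\le C_Nr,\qquad|\tilde u|\le C_{N,R}\,r^{1/12}\lambda^2 .
\]
\end{proposition}

\begin{proof}
Let $\beta$ and $u$ be as in Lemma \ref{first}. The eigenvalues of $\beta$ and $\beta_0$ lie in $[\Lambda^{-1},\Lambda]$ for some $\Lambda=\Lambda(N)$. Take $\theta$ and $\delta$ from Lemma \ref{flat}. After increasing $R$, \eqref{model} shows that for large $t$
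\[
|\beta-\beta_0|\le\delta\qquad\text{on }\mathcal B\cap\{|y|\ge\delta R\lambda\}.
\]
Put $\rho_j=\theta^j\rho_0$ and $\kappa_j=\theta^{-j/7}r^{1/3}$. Let $k$ be the largest index with $\rho_k\ge R\lambda$. For $j\le k$,
\[
r^{1/3}\le\kappa_j\le r^{1/3}(\rho_0/\lambda)^{1/7}=r^{1/12}.
\]
So for large $t$ we have $\kappa_j\le\delta$ and $C_Nr\le\delta\kappa_j$.

We claim that for each $j\le k$ there is an affine function $L_j$ with $|u-L_j|\le\kappa_j\rho_j^2$ on $B(w_0,\rho_j)$. For $j=0$ take $L_0=0$. Given $L_j$, the hypotheses of Lemma \ref{flat} hold with $\kappa=\kappa_j$ for
\[
U(w)=\frac{(u-L_j)(w_0+\rho_jw)}{\kappa_j\rho_j^2}
\]
and the metric whose coefficients are those of $\beta$ at $w_0+\rho_jw$. Since $\theta^{13/7}\kappa_j\rho_j^2=\kappa_{j+1}\rho_{j+1}^2$, the lemma produces $L_{j+1}$.

Now take $\tilde u=u-L_k$ and use $\rho_k<R\lambda/\theta$.
\end{proof}

\section{End of proof of the main theorem}\label{s7}

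\begin{proposition}\label{key}
Let $d_\infty$ be a subsequential limit on $X=M\times\Sigma$, and let $P\in X$. The Lipschitz function $F(z)=d_\infty(f(P),(p_0,z))$ on $\Sigma$ satisfies, for almost every $z$,
\[
dF(z)\wedge\tau=0\qquad\text{for all }\tau\in\mathcal T_z .
\]
\end{proposition}

\begin{proof}
The function $F$ is Lipschitz because $d_\infty\le d_{\KE}$. We work in the disc $|z|<1$. Fix real functions $\xi\in C_c^\infty(\C)$ and $\eta,\eta_1\in C_c^\infty(\{|z|<1\})$ with $\int\eta_1=1$. Fix $N\ge1$, and put $\hat x=(x-r)/\lambda$ and $\hat y=y/\lambda$. Define a real vector field $V$ by
\[
dx(V)=0,\qquad dy(V)=\frac iN\,\xi_{\bar\zeta}(\hat y),\qquad dz(V)=-\frac i{g(z)}A(\hat y,z)\,\xi_{\bar\zeta}(\hat y).
\]
Let $\mathcal A_t=\{|\hat x|\le1,\ \hat y\in\supp\xi,\ |z|\le1\}$, with the measure $d\mu=d^2\hat x\,d^2\hat y\,d^2z$. Below, $o(1)$ refers to $t\to\infty$ with $N$ fixed, and $C_\xi$ is independent of $N$.

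\textbf{Step 1.} We show that
\begin{equation}\label{short}
\int_{\mathcal A_t}|V|^2_{\omega(t)}\,d\mu\le\frac{C_\xi}{N^2}+o(1).
\end{equation}
Fix $|z_0|\le1$ and put $\hat w=(\hat x,\hat y,\hat z)=(w-w_0)/\lambda$. Choose a cutoff function $\varrho(\hat w)\ge0$, independent of $N$ and $t$, which equals $1$ on $\{|\hat x|\le1,\ \hat y\in\supp\xi,\ |\hat z|\le1\}$. Choose $R$ with $\supp\varrho\subset\{|\hat w|<R\}$.

On this ball we have, uniformly in $z_0$,
\[
\zeta=\hat y+o(1),\qquad\ve\,d\zeta(V)=i\xi_{\bar\zeta}(\hat y)+o(1).
\]
Hence $\vartheta(V)=o(1)$, and $|V|^2_{\beta_1}\le C_\xi N^{-2}+o(1)$.

The components $V^j=dw_j(V)$ have bounded derivatives with respect to $\hat w$. So for the function $\tilde u$ of Proposition \ref{close},
\[
\int\varrho\,\frac{\partial^2\tilde u}{\partial w_j\partial\bar w_k}V^j\overline{V^k}\,d^6\hat w=\int\frac{\tilde u}{\lambda^2}\,\frac{\partial^2\big(\varrho V^j\overline{V^k}\big)}{\partial\hat w_j\partial\bar{\hat w}_k}\,d^6\hat w=o(1).
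\]
That proposition therefore gives $\int\varrho|V|^2_{\omega(t)}d^6\hat w\le C_\xi N^{-2}+o(1)$, uniformly in $z_0$. Cover $\{|z|\le1\}$ by $O(\lambda^{-2})$ discs of radius $\lambda$ and sum. Since $d^2z=\lambda^2d^2\hat z$, this proves \eqref{short}.

\textbf{Step 2.} Let $F_t=d_t(P,\cdot)$ and
\[
I_t=\int_{\mathcal A_t}\eta_1(\hat x)\,\eta(z)\,V(F_t)\,d\mu .
\]
Since $|V(F_t)|\le|V|_{\omega(t)}$ almost everywhere, \eqref{short} gives $|I_t|\le C_{\xi,\eta,\eta_1}/N+o(1)$.

Now integrate by parts. The $y$-component of $V$ has compact support in $y$. It is divergence free, because $\re(i\xi_{\zeta\bar\zeta})=0$. So it contributes nothing, and
\[
I_t=-2\int_{\mathcal A_t}\eta_1\,F_t\,\re\,\partial_z\big(\eta\,dz(V)\big)\,d\mu .
\]
On $\mathcal A_t$, the distance from $f(w)$ to $(p_0,z)$ tends to zero uniformly. Along the subsequence defining $d_\infty$, we thus have $\sup_{\mathcal A_t}|F_t-F(z)|\to0$. Therefore
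\[
I_t\longrightarrow2\int\eta\,\re(b_\xi F_z)\,d^2z,\qquad b_\xi(z)=\frac i{g(z)}\int\xi(\zeta)A_{\bar\zeta}(\zeta,z)\,d^2\zeta .
\]
This limit does not depend on $N$, so it is zero. Since $\eta$ is arbitrary, $\re(b_\xi F_z)=0$ almost everywhere.

Let $\xi$ run through a countable dense family. We find that, for almost every $z$, $\operatorname{Im}(A_{\bar\zeta}(\zeta,z)F_z)=0$ for all $\zeta$. This says that $dF\wedge\tau_\zeta=0$, and Lemma \ref{decomp} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
(1) Suppose $\tau_\zeta\ne0$ at $z_1$, and choose $P$ over $(p_0,z_1)$. Near $z_1$, the kernel of $\tau_\zeta$ is a smooth line field. By Proposition \ref{key}, the derivative of $F$ along it vanishes almost everywhere. By Fubini's theorem and continuity, $F$ is constant on its leaves. So $d_\infty$ vanishes on an arc of $D$.

The quotient map from $(Y,d_{\KE})$ to the limit is then surjective and $1$-Lipschitz, but not injective. A $1$-Lipschitz surjection of a compact metric space onto itself is an isometry \cite[Theorem 1.6.15]{BBI01}. Hence the limit is not isometric to $(Y,d_{\KE})$.

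(2) Here Proposition \ref{key} gives $dF=0$ almost everywhere. Taking $P$ over $D$, we see that $d_\infty$ vanishes on $D\times D$. The maximality of $d_D$ gives $d_\infty\le d_D$, so $d_\infty=d_D$ by Theorem \ref{thmB}. This holds for every subsequential limit, so the flow converges to $Y_D$.

The space $Y_D$ is a topological manifold outside one point. On the other hand, at each point of $D$ the local homology of $Y$ is the reduced homology of $S^3/\mathbb Z_4$, shifted by three. It has torsion, so $Y$ is not a manifold at any point of $D$. The two spaces are therefore not homeomorphic.

(3) The condition that $\mathcal T_z=T_z^*\Sigma$ for all $z$ is open, by compactness. To see that it is dense, choose nonzero tangent vectors $e_1,\dots,e_4$ at four distinct points of $\Gamma$. Choose real functions $b_j\in C^\infty(M)$ with $dd^cb_j(e_k,Je_k)=\delta_{jk}$. For $(1,0)$-forms $\alpha_j$ on $\Sigma$, put
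\[
\Xi=\sum_{j=1}^4i\big(\partial b_j\wedge\bar\alpha_j+\alpha_j\wedge\bar\partial b_j\big).
\]
This is a real $(1,1)$-form, and $d\Xi(e_k,Je_k,\cdot)=-2\re\alpha_k$ on $T\Sigma$. So adding $\Xi$ to $\omega_0$ makes an arbitrary small perturbation of the four $1$-forms $d\omega_0(e_k,Je_k,\cdot)$. The real $2\times4$ matrices of rank at most one have codimension three, and $\Sigma$ has real dimension two. By transversality, for a generic perturbation the four forms span $T^*_z\Sigma$ at every $z$.

Finally, let $\omega_K$ be a K\"ahler metric on $X$, and let $\alpha_1\ne0$ be a small holomorphic $1$-form on $\Sigma$. Take $\alpha_2=i\alpha_1$, $\alpha_3=\alpha_4=0$ and $\omega_0=\omega_K+\Xi$. Then $\partial\omega_0=-\sum dd^cb_j\wedge\alpha_j$ is closed, so $\omega_0$ is pluriclosed. Moreover $\mathcal T_z=T_z^*\Sigma$ away from the finitely many zeros of $\alpha_1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
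Let $W$ be a product of $n-3$ hyperbolic curves, with its K\"ahler-Einstein metric $\omega_W$. Let $\omega_0$ be as in Theorem \ref{thmC}(2). The flow on $M\times\Sigma\times W$ starting from $\omega_0+\omega_W$ is $\omega(t)+\omega_W$, and it converges to $Y_D\times W$. The non-manifold locus of this space has topological dimension at most $2n-6$. That of the canonical model $Y\times W$ is $D\times W$, of dimension $2n-4$. So the two are not homeomorphic.
\end{proof}

\begin{thebibliography}{BCHM10}

\bibitem[BCHM10]{BCHM10} C.~Birkar, P.~Cascini, C.~Hacon, J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[Bou04]{Bou04} S.~Boucksom, \emph{Divisorial Zariski decompositions on compact complex manifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. 37 (2004).

\bibitem[BBI01]{BBI01} D.~Burago, Y.~Burago, S.~Ivanov, \emph{A course in metric geometry}, Amer. Math. Soc., 2001.

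\bibitem[Caf89]{Caf89} L.~Caffarelli, \emph{Interior a priori estimates for solutions of fully non-linear equations}, Ann. of Math. 130 (1989).

\bibitem[CT15]{CT15} T.~Collins, V.~Tosatti, \emph{K\"ahler currents and null loci}, Invent. Math. 202 (2015).

\bibitem[EGZ09]{EGZ09} P.~Eyssidieux, V.~Guedj, A.~Zeriahi, \emph{Singular K\"ahler-Einstein metrics}, J. Amer. Math. Soc. 22 (2009).

\bibitem[GT01]{GT01} D.~Gilbarg, N.~Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem[Gil13]{Gil13} M.~Gill, \emph{The Chern-Ricci flow on smooth minimal models of general type}, arXiv:1307.0066.

\bibitem[Guo17]{Guo17} B.~Guo, \emph{On the K\"ahler Ricci flow on projective manifolds of general type}, Int. Math. Res. Not. (2017).

\bibitem[GKSS25]{GKSS25} B.~Guo, S.~Ko\l odziej, J.~Song, J.~Sturm, \emph{H\"older estimates for degenerate complex Monge-Amp\`ere equations}, arXiv:2508.20933.

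\bibitem[GPSS24]{GPSS24} B.~Guo, D.~H.~Phong, J.~Song, J.~Sturm, \emph{Diameter estimates in K\"ahler geometry}, Comm. Pure Appl. Math. 77 (2024).

\bibitem[GSS26]{GSS26} B.~Guo, J.~Song, J.~Sturm, \emph{Ricci entropy, RCD structures and K\"ahler spaces}, arXiv:2609.28986.

\bibitem[GSW16]{GSW16} B.~Guo, J.~Song, B.~Weinkove, \emph{Geometric convergence of the K\"ahler-Ricci flow on complex surfaces of general type}, Int. Math. Res. Not. (2016).

\bibitem[Kob85]{Kob85} R.~Kobayashi, \emph{Einstein-K\"ahler V-metrics on open Satake V-surfaces with isolated quotient singularities}, Math. Ann. 272 (1985).

\bibitem[Laz04]{Laz04} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[LTZ26]{LTZ26} M.-C.~Lee, V.~Tosatti, J.~Zhang, \emph{Gromov-Hausdorff limits of immortal K\"ahler-Ricci flows}, arXiv:2602.19913.

\bibitem[Li21]{Li21} Y.~Li, \emph{On collapsing Calabi-Yau fibrations}, J. Differential Geom. 117 (2021).

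\bibitem[PS10]{PS10} D.~H.~Phong, J.~Sturm, \emph{The Dirichlet problem for degenerate complex Monge-Amp\`ere equations}, Comm. Anal. Geom. 18 (2010).

\bibitem[Sav07]{Sav07} O.~Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations 32 (2007).

\bibitem[Sko72]{Sko72} H.~Skoda, \emph{Application des techniques $L^2$ \`a la th\'eorie des id\'eaux d'une alg\`ebre de fonctions holomorphes avec poids}, Ann. Sci. \'Ec. Norm. Sup\'er. 5 (1972).

\bibitem[Son14]{Son14} J.~Song, \emph{Riemannian geometry of K\"ahler-Einstein currents}, arXiv:1404.0445.

\bibitem[ST17]{ST17} J.~Song, G.~Tian, \emph{The K\"ahler-Ricci flow through singularities}, Invent. Math. 207 (2017).

\bibitem[Sun26a]{Sun26a} H.~Sun, \emph{Gromov-Hausdorff limits of the Chern-Ricci flow on smooth Hermitian minimal models of general type}, arXiv:2604.04710.

\bibitem[Sun26b]{Sun26b} H.~Sun, \emph{Convergence of the Chern-Ricci flow on complex minimal surfaces of general type}, arXiv:2605.22347.

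\bibitem[TZ16]{TZ16} G.~Tian, Z.~L.~Zhang, \emph{Convergence of K\"ahler-Ricci flow on lower-dimensional algebraic manifolds of general type}, Int. Math. Res. Not. (2016).

\bibitem[TW15]{TW15} V.~Tosatti, B.~Weinkove, \emph{On the evolution of a Hermitian metric by its Chern-Ricci form}, J. Differential Geom. 99 (2015).

\bibitem[TW22]{TW22} V.~Tosatti, B.~Weinkove, \emph{The Chern-Ricci flow}, Atti Accad. Naz. Lincei Rend. Lincei Mat. Appl. 33 (2022).

\bibitem[Var08]{Var08} D.~Varolin, \emph{Division theorems and twisted complexes}, Math. Z. 259 (2008).

\bibitem[Vu23]{Vu23} D.-V.~Vu, \emph{Continuity of functions in complex Sobolev spaces}, arXiv:2312.01635.

\bibitem[Wan18]{Wan18} B.~Wang, \emph{The local entropy along Ricci flow. Part A: the no-local-collapsing theorems}, Camb. J. Math. 6 (2018).

\end{thebibliography}

\end{document}
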